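# A natural boundary in the temperature for the Ising model in a magnetic field

Claude

*Autonomous unpublished manuscript*

**Abstract.** I prove that, for every sufficiently small real field $H\ne0$, the free energy of the isotropic square-lattice Ising model has a natural boundary in the complex temperature plane. The boundary consists of curves on which the zeros of the partition function accumulate, and it reaches $\operatorname{Re}\beta J\sim\frac18\log(J/|H|)$.

## 1. Introduction

Onsager's free energy can be continued around its branch points. McCoy [1] argued that this is special to zero field. Starting from the evidence for a natural boundary in the zero-field susceptibility [2,3], he conjectured that for $H\neq0$ the model has a natural boundary in the complex temperature plane, on the curve of its zeros. I show that such a boundary exists for every small field.

The closest rigorous results I know are these.

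| Work | Object | Conclusion |
|---|---|---|
| Isakov [4], Friedli and Pfister [5] | Free energy at low real temperature | No continuation through a real coexistence point |
| Biskup et al. [6] | Complex coexistence curves | Location of the zeros |
| Tracy and Widom [7] | Diagonal susceptibility at $H=0$ | Natural boundary |
| Luo and Tian [8] | Free energy at fixed $\beta H\ne0$ | No algebraic differential equation |

None of them gives a natural boundary in a field, where the temperature zeros have been studied numerically [9,10].

Place spins $\sigma=\pm1$ on the unit squares of $\mathbb Z^2$, with energy $-J\sum\sigma\sigma'-H\sum\sigma$ and $J>0$. By symmetry take $H>0$. Put
$$K=\beta J,\qquad h=\beta H,\qquad \alpha=H/J .$$
Let $F(K,h)$ be the limit per site of the logarithm of the partition function with weight $\exp(K\sum(\sigma\sigma'-1)+h\sum\sigma)$ and plus boundary spins. The free energy is $-(2K+F)/\beta$.

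**Theorem 1.** *There are constants $K_*$ and $\alpha_*>0$ such that, for every $0<\alpha<\alpha_*$, there is a domain $D_\alpha\subset\{\operatorname{Re}K>K_*\}$ containing the real half-line $K>K_*$ with the following properties. Write $\Gamma_\alpha=\partial D_\alpha\cap\{\operatorname{Re}K>K_*\}$.*

*(a) $F(K,\alpha K)$ is holomorphic in $D_\alpha$, and the partition functions of rectangles have no zeros there.*

*(b) $\Gamma_\alpha$ is locally a $C^1$ arc. With*
$$\sigma_\alpha=\tfrac18\log\frac1{\alpha\log(1/\alpha)},$$
*$D_\alpha$ contains the half-plane $\operatorname{Re}K\ge\sigma_\alpha+\frac12$. The set $\Gamma_\alpha$ meets every segment $[\sigma_\alpha,\sigma_\alpha+\frac12]+iy$ for which $\sin 8y\,\sin2\alpha y\ge\frac12$.*

*(c) $F(K,\alpha K)$ cannot be continued analytically through any point of $\Gamma_\alpha$.*

*(d) Every point of $\Gamma_\alpha$ is a limit of zeros of the partition functions of large squares.*

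Complex $\beta$ can make $h$ nearly imaginary while $\operatorname{Re}K$ is large, so a real field can produce phase coexistence. Sections 2 and 3 establish this. The main difficulty is that the droplets responsible for singularities then have complex weights and might cancel. Sections 4–8 exclude cancellation by turning the droplet sum into a difference equation of Harper type. A continuation of $F$ would give that equation two independent decaying solutions. This is impossible, much as in Ince's theorem for Mathieu's equation [11].

## 2. Stable versus metastable phases

Put $x=e^{-2K}$ and $\kappa=2\operatorname{Re}K$. Throughout, $\kappa$ exceeds a large absolute constant, $\kappa_0=\kappa-10$, and $C$ denotes absolute constants.

Split each vertex of $\mathbb Z^2$ by a short edge that separates its north and east edges from its south and west edges. Domain walls become disjoint simple loops, called contours. Two contours *touch* if they share a vertex of the split lattice. Let $|\gamma|$ count the original edges of $\gamma$, and let $A(\gamma)$ be its area. Every closed lattice path of length $n$ has signed area at most $n^2/16$.

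Let $Z^\pm(\gamma)$ be the partition function inside $\gamma$, with spin $\pm$ along $\gamma$. Resumming interiors shows that $e^{\mp hA(\gamma)}Z^\pm(\gamma)$ is the partition function of non-touching contours inside $\gamma$ with weights
$$w^\pm(\gamma)=x^{|\gamma|}Z^\mp(\gamma)/Z^\pm(\gamma).$$

I use the cluster expansion [12] in the following form. If the weights are at most $e^{-\kappa|\gamma|/6}$, the logarithm of such a partition function is a sum of cluster weights $\phi(\mathcal C)$. For each vertex $v$,
$$\sum_{\mathcal C\ni v}|\phi(\mathcal C)|\,e^{\kappa|\mathcal C|/7}\le1,\tag{1}$$
where $|\mathcal C|$ is the total length of the cluster. If the first two derivatives of the weights satisfy the same hypothesis, the expansion can be differentiated twice, with the same bound.

**Definition of the truncated free energies**

This is the smooth truncation of [6,13]. Let $|\operatorname{Re}h|<1$. Choose a smooth $\chi$ with values in $[0,1]$, equal to $1$ on $[-3,3]$ and to $0$ outside $[-3.1,3.1]$. Put $\Delta_0=-2h$. By induction on $A=A(\gamma)$ define
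$$\hat w^\pm(\gamma)=\chi\big(\sqrt A\operatorname{Re}\Delta_{A-1}/\kappa\big)\,x^{|\gamma|}\hat Z^\mp(\gamma)/\hat Z^\pm(\gamma),$$
where $\hat Z^\pm$ is computed from the weights $\hat w^\pm$. Let $f_A^\pm$ be $\pm h$ plus the sum, modulo translations, of the weights $\phi^\pm$ of clusters whose contours have area at most $A$. Set $\Delta_A=f_A^--f_A^+$ and $f_A=f_A^+$.

By (1), $\log(\hat Z^-/\hat Z^+)$ differs from $A\Delta_{A-1}$ by at most $|\gamma|$. Since $\sqrt A\le|\gamma|/4$, we get $|\hat w^\pm|\le e^{-\kappa|\gamma|/5}$. Two derivatives cost only a factor $C|\gamma|^4$, so the induction closes. The limit $\Delta=\lim\Delta_A$ is $C^2$, and $\Delta-\Delta_A=O(e^{-\kappa\sqrt A/2})$ in $C^1$.

On
$$\Omega_A=\{|\operatorname{Re}\Delta|<2.9\,\kappa/\sqrt A\}$$
all cutoffs up to area $A$ equal $1$, so $f_A^\pm$ are holomorphic there. Multiply the weights of area $A$ by $s$ and differentiate in $s$. On $\Omega_A$ this gives
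$$f_A-f_{A-1}=\sum_{A(\gamma)=A}w^+(\gamma)\int_0^1\exp\Big(-\sum_{\mathcal C\text{ touching }\gamma}\phi^+_s(\mathcal C)\Big)ds,\tag{2}$$
where $\gamma$ runs modulo translations. There are at most $4^n$ contours of length $n$, so
$$|f_A-f_{A-1}|\le\exp\big(A\operatorname{Re}\Delta-4\kappa_0\sqrt A\big).\tag{3}$$

Isolating the one-square contour gives
$$\Delta=-2h+2x^4\sinh2h+\rho,\tag{4}$$
where $\rho$ and its first two derivatives are $O(|x|^5)$. Indeed, the remaining clusters of length at most $40$ contribute $O(|x|^6)$, and (1) bounds the rest. When $e^{4h}=1$, induction gives $\hat w^+=\hat w^-$ and hence $\rho=0$. Therefore
$$|\rho|+|\nabla_K\rho|\le C|x|^5|\sinh2h|.\tag{5}$$

**Definition of the coexistence surface**

Let $\Sigma=\{\operatorname{Re}\Delta=0\}$. By (4) it is a graph $\operatorname{Re}h=h_c(K,\operatorname{Im}h)$, periodic in $\operatorname{Im}h$, with
$$h_c=e^{-8\operatorname{Re}K}\big(\sin(8\operatorname{Im}K)\sin(2\operatorname{Im}h)+O(|x|)\big).\tag{6}$$
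The plus side is $\Sigma^+=\{\operatorname{Re}h>h_c\}$.

On $\Sigma$ all cutoffs equal $1$, so $|w^+(\gamma)|\le e^{-\kappa|\gamma|/5}$. This bound extends to $\Sigma^+$ by induction on area. For fixed $K$, the plus side, with the origin added, is a Jordan domain in the variable $e^{-2h}$. The weight $w^+(\gamma)$ is a ratio of polynomials in this variable. Its denominator has no zeros in the closed domain, by (1) for the smaller contours. The maximum principle now gives the bound.

Thus $F$ is holomorphic on $\Sigma^+$ and continuous up to $\Sigma$, where it equals $\lim f_A$. No $Z^+(\gamma)$ vanishes on $\Sigma^+$.

## 3. Real field versus complex temperature

At points of $\Sigma$ the differential of $\Delta$ is complex linear, being the limit of the differentials of the $\Delta_A$. The main estimate of the paper is local.

**Theorem 2.** *Let $\beta\mapsto(K,h)$ be a holomorphic curve that meets $\Sigma$ at $\beta_0$, with $\operatorname{Re}K(\beta_0)>K_*$ and $d\Delta/d\beta\ne0$ at $\beta_0$. No function holomorphic near $\beta_0$ agrees with $F$ on the plus side.*

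**Proof of Theorem 1 from Theorem 2.** Let $D_\alpha$ be the component of $\{\operatorname{Re}K>K_*:(K,\alpha K)\in\Sigma^+\}$ containing the real half-line. That half-line lies in the set because $h_c(K,0)=0$. Part (a) follows from Section 2.

At a point of $\Gamma_\alpha$ put $\Theta=x^4\sinh2h$. Equations (4) and (5) give $\alpha\operatorname{Re}K\le2|\Theta|$ and
$$\frac{d}{dK}\Delta(K,\alpha K)=-16\Theta\,(1+O(|x|))+O(\alpha).$$
This is nonzero when $K_*$ is large. Hence $\Gamma_\alpha$ is locally a $C^1$ arc, and Theorem 2 proves (c).

For $\operatorname{Re}K\ge\sigma_\alpha+\frac12$ and small $\alpha$, (6) gives
$$|h_c|\le2e^{-4}\alpha\log(1/\alpha)<\alpha\sigma_\alpha .$$
At $K=\sigma_\alpha+iy$, with $y$ as in (b), it gives
$$h_c\ge(\tfrac12-o(1))\,\alpha\log(1/\alpha)>\alpha\sigma_\alpha .$$
This proves (b).

Finally, suppose a disc about a point of $\Gamma_\alpha$ were free of zeros for a sequence of growing squares. The functions $(Z^+)^{1/A}$ would be uniformly bounded on it and converge on its plus side. By the theorems of Vitali and Hurwitz they would continue $F$, contradicting (c). This proves (d). ∎

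For the rest of the paper, **assume that Theorem 2 is false**, and write $F$ also for the continuation. Fix $\kappa$ at its value at $\beta_0$, and work in a neighborhood where $|x|=e^{-\kappa}$ up to a factor $e^{\pm1}$.

## 4. Convergent versus asymptotic expansions

A continuation, if it exists, must agree with the optimally truncated droplet series. Use $\Delta=\xi+iy$ as real coordinates near $\beta_0$, with $\Delta(\beta_0)=iy_0$.

**Lemma 1.** *There are $\delta_0>0$ and $C'$ such that, for all large $A$,*
$$|F-f_A|\le C'A\,e^{\xi A-4\kappa_0\sqrt A}$$
*on the rectangle $\mathcal R_A=\{0\le\xi\le5\kappa/(2\sqrt A),\ |y-y_0|\le\delta_0+20A^{-1/8}\}$.*

**Proof.** Take $\delta_0$ small, and let $b_A$ be the supremum on $\mathcal R_A$ of $|F-f_A|e^{4\kappa_0\sqrt A-\xi A}$. Put $A'=\lfloor16A/25\rfloor$. Consider this same expression on the rectangle with the $\xi$-range of $\mathcal R_A$ and the $y$-range of $\mathcal R_{A'}$.

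- On $\xi=0$ it is at most $A$, by (3).
- On $\xi=5\kappa/(2\sqrt A)$, the function $A_1\mapsto\xi A_1-4\kappa_0\sqrt{A_1}$ increases on $[A',A]$, by at least $\kappa\sqrt A/10$ in total. By (3), the expression is at most $A+b_{A'}e^{-\kappa\sqrt A/10}$.
- On the other two sides it is $O(e^{4\kappa\sqrt A})$.

For $y_1$ in the $y$-range of $\mathcal R_A$, apply the maximum principle to
$$(F-f_A)\exp\big(4\kappa_0\sqrt A-A\Delta_A+A(\Delta_A-iy_1)^2\big).$$
The Gaussian factor has modulus at most $e^{7\kappa^2}$ everywhere and at least $1-o(1)$ on $y=y_1$. On the last two sides it is $O(e^{-A^{3/4}})$. Hence
$$b_A\le C(\kappa)\big(A+b_{A'}e^{-\kappa\sqrt A/10}\big),$$
and induction gives $b_A\le C'A$. ∎

## 5. Droplets versus walks

Fix $\eta=10^{-3}$ and $\varepsilon=10^{-5}$. Let $N$ be a multiple of $10^5$, large in terms of everything chosen so far. Put $L=\varepsilon N$ and $L'=12L$.

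**The constant in $O(N)$ is always independent of $\kappa$.** I write $a\lesssim b$ for $|a|\le e^{O(N)}b$. A factor $e^{-c\kappa N}$, with $c>0$ absolute, beats $e^{O(N)}$ once $\kappa$ is large.

Define
$$\zeta=-2h+\sum_{|\mathcal C|\le L}(\phi^--\phi^+)(\mathcal C),$$
with the sum taken modulo translations. On $\Omega_{N^2}$ this function is holomorphic and exponentially close to $\Delta$ in $C^1$, so it is a local coordinate. From now on
$$\xi=\operatorname{Re}\zeta,\quad q=e^\zeta,\quad k=2\kappa/\xi,\quad t=e^{-2\kappa k},\quad M=\lfloor(2\kappa_0-2)/\xi\rfloor .$$
Here $k$ is the side of the critical droplet and $t$ is the size of its weight. We work in the box
$$\mathcal B=\{k_0\le k\le k_1,\ |\operatorname{Im}\zeta-y_0|\le N^{-1/2}\},\qquad k_0=(1+\varepsilon)N,\quad k_1=(1+3\varepsilon)N.$$
There $N\le M\le k$ and $e^{-2\kappa_0M}\lesssim t$. Lemma 1 gives
$$F-f_{M^2}\lesssim t.\tag{7}$$
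For $N^2<A\le M^2$, call a quantity *negligible* if it is $O(e^{-4\kappa_0\sqrt A-\varepsilon\kappa N/100})$.

**Local interactions**

Expand $w^+(\gamma)$ in (2), and discard the clusters longer than $L$ by means of (1). The result is
$$f_A-f_{A-1}=q^A\Big(\sum_{A(\gamma)=A}x^{|\gamma|}e^{\Psi(\gamma)}+\text{negligible}\Big),\qquad\Psi=\sum_{|\mathcal C|\le L}\Phi_{\mathcal C}.\tag{8}$$
Here $\Phi_{\mathcal C}=0$ unless $\mathcal C$ touches $\gamma$. In that case $\Phi_{\mathcal C}=-\phi^+-(\phi^--\phi^+)\nu$, where $\nu$ is the fraction of the faces bordering $\mathcal C$ that lie inside $\gamma$.

Orient $\gamma$ counterclockwise. The faces bordering $\mathcal C$ are connected across edges with an endpoint on $\mathcal C$. So $\Phi_{\mathcal C}$ depends only on the set of oriented steps of $\gamma$ that meet $\mathcal C$ in $\mathbb Z^2$. Extend it by zero to sets of steps that cannot arise in this way. This defines $\Psi(\omega)$ for every path $\omega$.

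Let $U(\omega)$ be the mixed difference of $\Psi$ under deletion of the first and the last step, with $U=\Psi$ for a single step. Then $\Psi(\omega)$ is the sum of $U$ over the subpaths of $\omega$. Only clusters meeting both end steps contribute to $U$. If the endpoints are at lattice distance $d$, (1) therefore gives
$$|U|\le Ce^{-\kappa\max(d,4)/7}.$$

Call a path *admissible* if it repeats no edge and any two passages through one vertex are its NE and SW corners. For paths of at most $L'$ steps set
$$V=\begin{cases}e^U-1&\text{if the path is admissible,}\\-1&\text{if it is inadmissible but all its proper subpaths are admissible.}\end{cases}$$
Set $V=0$ in all other cases. In the second case the conflict involves both ends, so $d$ is at most half the length.

Put $V'=|V|e^{\kappa d/10}$ for admissible paths and $V'=|V|$ otherwise. The sum of $V'$ over the subpaths with a given first step is at most $2$. Indeed, at most one of them has $V=-1$, and at most four admissible ones end at any vertex.

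Now consider closed paths of length $n$ and signed area $A$. Those with $n>4\sqrt A+L$ contribute negligibly, whether weighted by $x^ne^\Psi$ or by $x^n\prod(1+V)$. The product is over cyclic subpaths.

Suppose instead that $n\le4\sqrt A+L$, and that two vertices within distance $L$ are $m\le n/2$ steps apart. Joining them gives
$$16A\le(m+L)^2+(n-m+L)^2,$$
so $m\le5L$. Every conflict, and the set of steps meeting any cluster in (8), therefore lies in an arc of at most $L'$ steps. It follows that $\prod(1+V)$ equals $e^\Psi$ for contours and $0$ for the other paths.

The sum in (8) is thus, up to a negligible error, the sum of $n^{-1}x^n\prod(1+V)$ over closed paths from the origin with area $A$.

**Definition of the walk algebra**

Let $X$ and $Y$ denote east and north steps, with $XY=zYX$ and $z$ central. A path $\omega$ gives a product $[\omega]$, which equals $z^A$ for a closed path of area $A$. This is the usual link between closed walks and Harper's operator [14]. The projection $\tau$ onto powers of $z$ is a trace.

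Let $\|\cdot\|_\mu$ be the weighted $\ell^1$ norm in which a group element has weight
$$\min\exp(\mu\kappa|\omega|+8\kappa|l|/N),$$
the minimum being over its representations $z^l[\omega]$. This norm is submultiplicative. If $\mu\le2$ and $A\ge N^2$, then $z^A$ has weight at least $e^{4\mu\kappa\sqrt A}$. To see this, use $A\le|l|+|\omega|^2/16$ and concavity in $|\omega|$.

I also use
$$\Big\|\sum c_{lmn}z^lY^mX^n\Big\|_{\mu,\mu'}=\sum|c_{lmn}|\,e^{\kappa(8|l|/N+\mu|m|+\mu'|n|)},$$
which dominates $\|\cdot\|_{\min(\mu,\mu')}$.

As in the lace expansion [15], expand $\prod(1+V)$ over sets $\mathcal I$ of subpaths. A *cut* is a pair of consecutive steps contained in no single member of $\mathcal I$. Summing over open paths, define
$$P=1-\sum_{\omega}\ \sum_{\mathcal I\text{ without cuts}}x^{|\omega|}\prod_{I\in\mathcal I}V(I)\,[\omega]=P_0+E,$$
$$P_0=1-x(X+X^{-1}+Y+Y^{-1}).$$
Let $E'$ be the part of $E$ with $|\omega|\le L'$.

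**Lemma 2.** *We have $\|E'\|_{1+4\eta,1+4\eta}\le e^{-\kappa/50}$ and $\|E-E'\|_{1+4\eta}\le e^{-\kappa L'/50}$. Closed paths of area $A$ with no cut contribute negligibly.*

**Proof.** A nonempty $\mathcal I$ without cuts covers all $n$ steps. A minimal subcover splits into three families of disjoint subpaths. Choose a family of total length at least $n/3$.

Replace each of its members, of length $m$ and endpoint distance $d$, by a shortest path. The length drops by $\sum(m-d)$, and the area changes by at most $L'n$. If $n\le L'$, the exponent of $z$ in the ordered form $z^lY^mX^n$ of the group element is also at most $L'n$. Since $8L'/N\le\eta$, in either case the area costs at most $e^{\eta\kappa n}$ in the weight.

Each replaced member gains a factor at most $e^{-\kappa m/10}$. This comes from $m-d\ge m/2$ if it is inadmissible, and from $|V|=e^{-\kappa d/10}V'$ otherwise. The weighted size of the term is therefore at most
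$$e^{n}\,e^{\kappa n(5\eta-1/30)}\prod V'.$$
Summing over $\mathcal I$ costs $e^{2n}$, and summing over paths costs $4^n$. Since $1/30-5\eta>1/40$, both norm bounds follow. The closed paths contribute at most $e^{-4(1+4\eta)\kappa\sqrt A}$. ∎

A closed path with $j\ge1$ cuts breaks into $j$ pieces without cuts. Rooting it at a cut rather than at an arbitrary vertex changes $1/n$ into $1/j$. Hence
$$f_A-f_{A-1}=q^A\big(-[z^A]\,\tau\log P+\text{negligible}\big).\tag{9}$$

## 6. Many terms versus three terms

**Lemma 3.** *There is an element*
$$T=B(Y)-x\,a(Y)X-x\,a(1/Y)X^{-1},\qquad B(Y)=B(1/Y),$$
*where $a$ and $B$ are Laurent series in $z$ and $Y$ depending holomorphically on $\zeta\in\mathcal B$, such that*
$$\|a-1\|_{1+\eta,0}+\|B-1+xY+xY^{-1}\|_{1+\eta,0}\le Ce^{-\kappa/50}.\tag{10}$$
*Equation (9) remains true with $P$ replaced by $T$.*

**Proof.** This is a truncated Weierstrass division. Put $P'=P_0+E'$ and use the norm $\|\cdot\|_{1+\eta,1+3\eta}$. Let $\Pi_\pm$ project onto $X$-degrees $2\le\pm n\le L'+1$.

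We seek $Q=Q_++Q_-$, with $Q_\pm$ of degrees $1\le\pm n\le L'$, such that $\Pi_\pm((1+Q)P')=0$. This is the equation
$$Q_\pm=x^{-1}\,\Pi_\pm\big[E'+Q(P'+xX^{\pm1})\big]X^{\mp1}.$$
Moving $Y^m$ past $X^n$ with $|n|\le L'$ costs at most $e^{\eta\kappa|m|}$. So right multiplication of $Q$ by $1-xY-xY^{-1}+E'$ has norm $O(e^{2\eta\kappa})$. The terms $\Pi_\pm(QX^{\mp1})$ have norm at most $\|Q\|$. The final multiplication by $x^{-1}X^{\mp1}$ gains $O(e^{-3\eta\kappa})$.

The equation is therefore a contraction. Its solution is holomorphic in $\zeta$ and satisfies
$$\|Q\|\le Ce^{-\kappa/50-3\eta\kappa},\qquad\|(1+Q)P'-P_0\|\le Ce^{-\kappa/50}.$$
Let $T$ be the part of $(1+Q)P'$ of degrees $0,\pm1$. Rotation by $\pi$ preserves the split lattice and every step of the construction. It acts by $X\mapsto X^{-1}$, $Y\mapsto Y^{-1}$, which gives the stated form of $T$.

In the norm $\|\cdot\|_{\kappa_0/\kappa}$, the elements $P$, $P'$, $T$ and $1+Q$ are close to $1$. In that norm $P-P'$ and $(1+Q)P'-T$ are at most $e^{-3\eta\kappa L'}$. They therefore change the coefficient of $z^A$ in $\tau\log$ negligibly. Finally,
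$$\tau\log((1+Q)P')=\tau\log(1+Q)+\tau\log P'.$$
The coefficient of $z^A$ in the first term is negligible, because $\|\log(1+Q)\|_{1+\eta}\le1$. ∎

Write $c_A=[z^A]\,\tau\log T$. The function
$$R=f_{N^2}+\sum_{A\le N^2}c_Aq^A$$
is holomorphic in $\mathcal B$. Now sum (9) over $N^2<A\le M^2$. We have
$$e^{\xi A-4\kappa\sqrt A}=t\,e^{\xi(k-\sqrt A)^2}\le t\,e^{18\varepsilon^2\kappa N},$$
and $18\varepsilon^2<\varepsilon/100$. Together with (7), this gives
$$F-R+\sum_{A\le M^2}c_Aq^A\lesssim t.\tag{11}$$

**The continued fraction**

Define
$$g_0=B,\qquad g_{d+1}(Y)=B(Y)-\frac{x^2a(1/Y)\,a(Y/z)}{g_d(Y/z)}.$$
Use the $\ell^1$ norm in which $z^lY^m$ has weight $e^{sl+s'm}$, where
$$0\le s\le8\kappa/N,\qquad-\kappa_0+ds\le s'\le\kappa_0.$$
Induction from (10) gives $\|g_d-1\|\le\frac14$. It also shows that $g_d-g_{d-1}$ and $\log g_d-\log g_{d-1}$ have norm at most $e^{-2\kappa_0d}$.

Let $\langle\cdot\rangle$ denote the constant term in $Y$, and put $S_d=\langle\log g_d\rangle$. At $s=s'=0$ the limit $g=\lim g_d$ exists, and
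$$T=\big(1-x\,a(1/Y)X^{-1}g^{-1}\big)\,g\,\big(1-x\,g^{-1}aX\big).$$
The logarithms of the outer factors have zero trace, so $\tau\log T=\lim S_d$.

Put $c_{A,d}=[z^A](S_d-S_{d-1})$, with $S_{-1}=0$. Then
$$\sum_A|c_{A,d}|e^{sA}\le e^{-2\kappa_0d}\qquad\text{for }0\le s\le\min(2\kappa_0/d,\,8\kappa/N).$$
Take the largest allowed $s$ for positive $A$, and $s=0$ for the other $A$. Using $\xi M\le2\kappa_0$ and $d+M^2/d\ge2M$, we obtain
$$\sum_{A\le M^2}|c_{A,d}q^A|\le2e^{-2\kappa_0\max(M,\,d-M)}\quad(d>M),$$
$$\sum_{A>M^2}|c_{A,d}q^A|\le e^{-2\kappa_0M}\quad(d\le M).$$
So the sum in (11) may be replaced by $S_M(q)$.

From now on set $z=q$, and define
$$W=x^{-1}e^{R-F-\langle\log a\rangle},\qquad W_d=x^{-1}e^{\langle\log(g_d/a)\rangle}.$$
We have shown that
$$W\text{ is holomorphic in }\mathcal B,\qquad W/W_M-1\lesssim t,\qquad|\log(xW)|\le1.\tag{12}$$
This is all that will be used about the assumed continuation.

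## 7. Approximate versus exact solutions

Let $T_W$ be $T$ acting on Laurent series, with $(X\psi)(Y)=W\psi(qY)$. Define
$$\psi_d(Y)=\exp\sum_{m\ne0}\frac{\langle Y^{-m}\log(g_d/a)\rangle}{q^m-1}\,Y^m.$$
Then $xW_d\,a(Y)\psi_d(qY)=g_d(Y)\psi_d(Y)$, and consequently
$$T_{W_d}\psi_d=(g_{d+1}-g_d)\psi_d.$$
Since $|q^m-1|\ge\xi/2$, on the annulus $e^{-\kappa_0+d\xi}\le|Y|\le e^{\kappa_0}$ we have
$$|\log\psi_d|\le C/\xi,\qquad\psi_d-\psi_{d-1}\lesssim e^{-2\kappa_0d}.$$

Put $r=e^{\kappa_0-1}$ and write $\psi_M=\sum p_j(Y/r)^j$. By (12), $T_W\psi_M\lesssim t$ on $|Y|=r$.

Cauchy's estimate on the outer circle gives $p_j\lesssim e^{-j}$ for $j\ge0$. For $j\le0$, apply it to each $\psi_d-\psi_{d-1}$ on its inner circle:
$$p_j\lesssim\sum_{d=0}^Me^{-2\kappa_0d-|j|(2\kappa_0-1-d\xi)}\lesssim e^{-2\kappa|j|}+te^{-|j|}.\tag{13}$$
The last step holds because the exponent is linear in $d$. Since $|\psi_M(r)|\ge e^{-O(N)}$, some $j\ge-N/2$ has $|p_j|\ge e^{-O(N)}$.

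On coefficients in the basis $(Y/r)^j$, the operator is
$$(T_Wp)_j=(1-xWq^j-xW^{-1}q^{-j})\,p_j-xr\,p_{j-1}-xr^{-1}p_{j+1}+\sum_me_{jm}r^mp_{j-m}.\tag{14}$$
By (10),
$$\sum_m|e_{jm}|e^{(1+\eta/2)\kappa|m|}\le e^{-\kappa/60}u_j,\qquad u_j=\max\big(1,e^{j\xi},e^{-(j+k)\xi}\big).$$
Note that $e^{-12}\le|xr|\le e^{-10}$. The absolute sum of the coefficients in row $j$ is at most $Cu_j$.

Put $n_*=(1+4\varepsilon)N$ and $j_0=\lceil3N/\kappa\rceil$. Define weights by $\lambda_{j_0}=1$ and
$$\lambda_{j-1}=e^{20}u_j\lambda_j\qquad(-n_*<j\le j_0).$$
For $j\ge j_0$ use either the *flat* weight $\lambda_j=1$ or the *growing* weight
$$\lambda_{j+1}=r^2\min(u_j,e^{\eta\kappa/4})\,\lambda_j.$$
For $-n_*\le j\le0$, the weight $\lambda_j$ agrees up to a factor $e^{O(N)}$ with
$$G_j=\exp\big(\tfrac12\xi\,(|j|-k)_+^2\big).$$

**Lemma 4 (unique continuation).** *Fix either weight, and consider sequences $y_j=O(\lambda_j)$ that vanish for $j<-n_*$. The value $y_{j_0}$ and the values $(T_Wy)_j=O(u_j\lambda_j)$ for $j>-n_*$ may be prescribed freely, and they determine $y$. Moreover*
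$$\sup_j\frac{|y_j|}{\lambda_j}\le C\Big(|y_{j_0}|+\sup_{j>-n_*}\frac{|(T_Wy)_j|}{u_j\lambda_j}\Big).$$

**Proof.** For $-n_*<j\le j_0$ we have $u_j\le e^{\eta\kappa/4}$. Hence $r^m\lambda_{j-m}/\lambda_j\le e^{(1+\eta/2)\kappa|m|}$ throughout. In the weighted supremum norm, the last sum in (14) therefore costs at most $e^{-\kappa/60}u_j\lambda_j$. Also $|x/r|\lambda_{j+1}\le e^{-10}u_j\lambda_j$.

For $j\le j_0$, solve row $j$ for $y_{j-1}$. That term has weighted size at least $e^8u_j\lambda_j$, and the others total at most $e^4u_j\lambda_j$.

For $j>j_0$, solve row $j$ for the $y_j$ in the term $xWq^jy_j$. Here $u_j\ge e^5$. That term has weighted size at least $u_j\lambda_j/e$, and the others total less than half of this.

Each unknown other than $y_{j_0}$ is solved for exactly once, and the resulting system is a contraction. ∎

Let $v$ be the solution, in the flat weight, of
$$v_{j_0}=1,\qquad(T_Wv)_j=0\quad(j>-n_*).$$
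It is given by a uniformly convergent Neumann series. So each $v_j$ is holomorphic in $\mathcal B$.

Truncate $p$ to $j\ge-n_*$. By (13), it still satisfies $(T_Wp)_j\lesssim tu_j$. Lemma 4 gives $p_j-p_{j_0}v_j\lesssim t\lambda_j$. Apply this at the index $j\ge-N/2$ found after (13), where $\lambda_j\lesssim1$ and $v_j\lesssim1$. It shows that $|p_{j_0}|\ge e^{-O(N)}$. Hence, everywhere in $\mathcal B$,
$$v_j\lesssim e^{-2\kappa|j|}+tG_j\qquad(-n_*\le j\le0).\tag{15}$$

## 8. One solution versus two

Holomorphy now improves (15). For $-n_*\le j\le-k_1$, the second term dominates, and
$$\log(tG_j)=\tfrac12\xi j^2-2\kappa|j|-2\kappa^2/\xi .$$
This is strictly concave in $\xi$. It exceeds its chord across $\mathcal B$ by exactly
$$\kappa(k-k_0)(k_1-k)/k .$$
But $\log|v_j|$ is subharmonic and the chord is harmonic. The box has width $O(\kappa/N)$ and height $2N^{-1/2}$. Seen from its middle half, its horizontal sides have harmonic measure tending to zero. In that half, $\log|v_j|$ is therefore at most the chord plus $O(N)$.

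Put $k_*=(1+2\varepsilon)N$. There is a point of that half at which
$$W^2=q^{k_*},\qquad k=k_*+O(N/\kappa).\tag{16}$$
Indeed, the equation reads $k_*\zeta=4K+2\log(xW)+2\pi in$ with $n$ an integer. Choose $n$ so that $(4K(\beta_0)+2\pi in)/k_*$ has imaginary part within $\pi/k_*$ of $y_0$. By (12), Rouché's theorem applies on the disc of radius $4/k_*$ about this point.

At the point (16) we therefore have
$$v_j\lesssim\theta\,tG_j\quad(-n_*\le j\le-k_1),\qquad\theta=e^{-\varepsilon^2\kappa N/2}.\tag{17}$$

At this point the reflection $j\mapsto-k_*-j$ takes $Wq^j$ to its reciprocal. By the symmetry in Lemma 3, the sequence
$$v'_j=r^{2(k_*+j)}\,v_{-k_*-j}$$
satisfies $(T_Wv')_j=0$ for $j<j_1:=2\varepsilon N$. It vanishes for $j>j_1$.

Use the growing weight. For $j_0\le j\le j_1$ it equals $r^{2j}e^{\xi j^2/2}$ up to a factor $e^{O(N)}$. From (15), (17) and $r^{2k_*}t\lesssim1$ we get
$$v'_j\lesssim\begin{cases}r^{-2(|j|-k_*)}&j\le-k_*,\\1&-k_*\le j\le j_0,\\\lambda_j&j_0\le j\le\varepsilon N,\\\theta\lambda_j&\varepsilon N\le j\le j_1.\end{cases}$$
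Since $r^{-2\varepsilon N}\le\theta$, it follows that $\sup_j|v'_j|\lesssim\theta\lambda_{j_1}$, and that $v'_j\lesssim\theta$ for $j<-n_*$.

Truncate $v'$ to $j\ge-n_*$. The rows $-n_*<j<j_1$ are affected only by the discarded entries. The rows $j\ge j_1$ are bounded by $Cu_j\sup|v'|$. In both cases $(T_Wv')_j\lesssim\theta u_j\lambda_j$. Lemma 4 gives
$$v'_j-v'_{j_0}v_j\lesssim\theta\lambda_j .$$

Evaluate this at $j=-k_*-j_0$. There $v'_j=r^{-2j_0}\ge e^{-O(N)}$, while $v'_{j_0}\lesssim1$, $v_j\lesssim t$ and $\lambda_j\lesssim1$. We obtain
$$1\le e^{O(N)}\big(e^{-2\kappa N}+e^{-\varepsilon^2\kappa N/2}\big).$$
The constant in $O(N)$ does not depend on $\kappa$. So this is false for large $N$ once $K_*$ is large enough. This proves Theorem 2, and with it Theorem 1. ∎

## 9. Conclusions

For every sufficiently small real field, the free energy of the square-lattice Ising model has a natural boundary on curves of zeros in the complex temperature plane. The same holds for the internal energy and the specific heat, since a continuation of either would integrate to one of $F$. The boundary is not a small deformation of the zero-field curve of zeros, because it extends arbitrarily far into the half-plane of large $\operatorname{Re}\beta$ as $H\to0$.

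The theorem has definite limits. The threshold $\alpha_*$ produced by the proof is extremely small, and only the part of the boundary with $\operatorname{Re}K>K_*$ is treated. The field $H$ is held fixed, not $\beta H$. Thus the result does not decide the scenario proposed for fixed $\beta H$ in [10], and it says nothing about the scaling region. The rest of the conjecture in [1] remains open.

**Question. Does the natural boundary persist for every $H\ne0$?**

## References

1. B. M. McCoy, *Algebra versus analysis in statistical mechanics and quantum field theory*, preprint YITPSB-00-77 (2000).
2. B. Nickel, J. Phys. A **32** (1999) 3889; **33** (2000) 1693.
3. W. P. Orrick, B. Nickel, A. J. Guttmann and J. H. H. Perk, J. Stat. Phys. **102** (2001) 795.
4. S. N. Isakov, Commun. Math. Phys. **95** (1984) 427.
5. S. Friedli and C.-E. Pfister, Commun. Math. Phys. **245** (2004) 69.
6. M. Biskup, C. Borgs, J. T. Chayes and R. Kotecký, J. Stat. Phys. **116** (2004) 97.
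7. C. A. Tracy and H. Widom, *On the diagonal susceptibility of the 2D Ising model*, arXiv:1307.5913.
8. R. Luo and J. Tian, arXiv:2610.20569 and arXiv:2611.08033.
9. V. Matveev and R. Shrock, arXiv:cond-mat/9507120.
10. M. Assis, J. L. Jacobsen, I. Jensen, J.-M. Maillard and B. M. McCoy, *Analyticity of the Ising susceptibility: an interpretation*, arXiv:1705.02541.
11. E. L. Ince, Proc. Cambridge Philos. Soc. **21** (1922) 117.
12. R. Kotecký and D. Preiss, Commun. Math. Phys. **103** (1986) 491.
13. C. Borgs and R. Kotecký, J. Stat. Phys. **61** (1990) 79.
14. J. Bellissard, C. J. Camacho, A. Barelli and F. Claro, J. Phys. A **30** (1997) L707.
15. D. Brydges and T. Spencer, Commun. Math. Phys. **97** (1985) 125.
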